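\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\SL}{\mathrm{SL}(2,\C)}
\newcommand{\PSL}{\mathrm{PSL}(2,\C)}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sC}{\mathsf{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
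\numberwithin{equation}{section}

\begin{document}

\title{On the components of Bowditch's domain of discontinuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the set of $\SL$ characters of $F_2$ satisfying Bowditch's conditions, or equivalently the set of primitive-stable characters, has infinitely many connected components up to the action of $\Out(F_2)$. The components we construct contain no discrete representation. We obtain bounded components, and bounded Fatou components, in relative character varieties of the one-holed torus and the four-holed sphere. We also obtain infinitely many orbits of components for every orientable surface of positive genus with boundary.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In \cite{Bow}, Bowditch singled out the type-preserving representations of the once-punctured torus group into $\SL$ which satisfy two conditions on the traces of essential simple closed curves:
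\begin{enumerate}[(i)]
\item no such trace lies in $[-2,2]$;
\item only finitely many such traces have modulus at most $2$.
\end{enumerate}
He conjectured that these \emph{BQ-conditions} characterise the quasi-Fuchsian representations. The latter form a union of components of the set defined by (i) and (ii), so the conjecture says that there are no further components.

Tan, Wong and Zhang \cite{TWZ} removed the restriction on the boundary trace. They showed that the BQ-conditions define a domain of discontinuity $\B$ for the action of $\Out(F_2)$ on the character variety $\X\cong\C^3$. Maloni, Palesi and Tan \cite{MPT} constructed the corresponding domain for the four-holed sphere. By a different route, Minsky \cite{Min} found a domain of discontinuity for $\Out(F_n)$, the set of \emph{primitive-stable} characters, which is strictly larger than Schottky space. Lee and Xu \cite{LX} and Series \cite{Ser} proved that in rank two this set is $\B$, and Schlich \cite{Sch} proved the analogue for the four-holed sphere. See \cite{CMS} for a recent survey.

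These domains contain non-discrete representations, and it is natural to ask what they parametrise. Minsky finds his non-discrete examples next to the boundary of Schottky space. For real and imaginary characters of $F_2$, the domain is described by hyperbolic surfaces, possibly with a cone point \cite{Gol,GMST}. One might therefore expect $\B$ to be a single enlargement of Schottky space, in the spirit of Bowditch's conjecture. Computer pictures of a slice can be found in \cite{STY}, but to our knowledge it was not known whether $\B$ is connected. We show that it is very far from being so.

\begin{introthm}\label{thmA}
The set $\B$ of Bowditch, or primitive-stable, characters of $F_2$ has infinitely many $\Out(F_2)$-orbits of connected components. More precisely, there is a sequence of components $\mathcal U_n$, lying in distinct orbits, such that:
\begin{enumerate}[(i)]
\item every character in $\mathcal U_n$ has dense image in $\PSL$;
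\item the stabiliser of $\mathcal U_n$ in $\Out(F_2)$ is finite.
\end{enumerate}
\end{introthm}

So there are primitive-stable representations which cannot be deformed, through primitive-stable representations, to any discrete one. Moreover, the analogue of the Ahlfors finiteness theorem fails: the quotient $\B/\Out(F_2)$ has infinitely many components.

We next fix the boundary traces. Let $\X_\mu$ be the relative character variety of the one-holed torus with boundary trace $\mu-2$, and let $\X_{(a,b,c,d)}$ be that of the four-holed sphere with boundary traces $a,b,c,d$. These are affine cubic surfaces, and the mapping class group action on them is the monodromy of the Painlev\'e VI equation \cite{CL}. Rebelo and Roeder \cite{RR} developed a Fatou--Julia theory for this action. They showed that the Bowditch set lies in the Fatou set, and they found restrictions on the stabiliser of a bounded Fatou component. We know of no earlier example of such a component.

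\begin{introthm}\label{thmB}
For all $N\ge 1$ and $\delta>0$ there is $R>0$ with the following property. Suppose that $|\mu|\ge R$ and $\delta\le\arg\mu\le 2\pi-\delta$.
\begin{enumerate}[(i)]
\item The Bowditch set of $\X_\mu$ has at least $N$ bounded components lying in distinct mapping class group orbits.
\item If $4-a_0^2=\mu$, the same holds in $\X_{(a,b,c,d)}$ for all $(a,b,c,d)$ in a neighborhood of $(a_0,0,0,0)$ in $\C^4$.
\end{enumerate}
Each of these components is contained in a bounded component of the Fatou set.
\end{introthm}

The theorem covers large negative $\mu$, when $\X_\mu$ contains the Teichm\"uller space of tori with a long geodesic boundary. Thus the extension of Bowditch's conjecture to such tori fails even in its weakest form, namely that every component of the Bowditch set contains a discrete representation.

For a general surface the role of $\B$ is played by the set of \emph{simple-stable} characters, whose definition is recalled in \S\ref{s:higher}.

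\begin{introthm}\label{thmC}
Let $\Sigma$ be a compact orientable surface of genus at least one with non-empty boundary. The set of simple-stable $\SL$ characters of $\pi_1(\Sigma)$ has infinitely many mapping class group orbits of components in which every character has dense image in $\PSL$.
\end{introthm}

The proofs rest on the observation that no path in $\B$ crosses a \emph{wall}, that is, a locus where some simple closed curve has trace in $(-2,2)$. We enclose a point of $\B$ by finitely many walls. When two generators have very small traces, the traces of their neighbors form approximate arithmetic progressions. Some of our walls keep these progressions close to the real axis. Other walls, attached where a term passes through $1$ or $\sqrt2$, stop them from sliding along it. This is enough for Theorem \ref{thmB}. In $\C^3$ a path might still escape by making the boundary trace small. To prevent this we use a solution of Pell's equation $l^2-2k^2=-1$ to place two walls so close together that the gap between them closes while the boundary trace is still large.

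Our combinatorial tools are those of \cite{Bow,TWZ,MPT}. Arithmetic progressions produced by twisting are familiar from the study of rank two cusps, notably in Bromberg's work \cite{Bro}. Slices of quasi-Fuchsian space on which the trace of one interior curve is fixed were already known to be disconnected in some cases \cite{KY}. Those slices are not invariant under the mapping class group, and their components are joined in the ambient space.

The paper is organized as follows. In \S\ref{s:not} we fix notation and recall the results we use. In \S\ref{s:markoff} we construct the enclosures. In \S\ref{s:domain} we find Bowditch characters inside them and prove Theorem \ref{thmA}. Theorems \ref{thmB} and \ref{thmC} are proved in \S\ref{s:relative} and \S\ref{s:higher}. In \S\ref{s:conclusion} we list the cases that our method does not reach.

\section{Notation}\label{s:not}

\subsection{Markoff maps}
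Let $F_2=\langle A,B\rangle$ be the fundamental group of the one-holed torus $T$. We identify its character variety $\X$ with $\C^3$ by
$$(x,y,z)=(\tr A,\tr B,\tr AB).$$
We put
$$\mu=x^2+y^2+z^2-xyz=\tr[A,B]+2,$$
and denote the level sets of this function by $\X_\mu$.

The essential non-peripheral simple closed curves on $T$ correspond to the complementary \emph{regions} of the trivalent tree dual to the Farey triangulation. Two regions are \emph{neighbors} if they share an edge. A character gives a function $\phi$ on the set of regions, its \emph{Markoff map}, by taking traces. We write $X$ and $Y$ for the regions of $A$ and $B$.

The neighbors of a region of value $u$ form a bi-infinite sequence whose values satisfy $w_{n+1}=uw_n-w_{n-1}$. Hence
\begin{equation}\label{eq:neigh}
w_n=U_n(u)\,w_1-U_{n-1}(u)\,w_0 \qquad (n\in\Z),
\end{equation}
where $U_n(2\cos\vartheta)=\sin n\vartheta/\sin\vartheta$. We shall use
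$$U_2=u,\qquad U_3=u^2-1,\qquad U_4=u^3-2u.$$

\subsection{The BQ-conditions}
Let $\Omega_\phi(2)$ be the set of regions on which $|\phi|\le2$. The set $\B\subset\X$ consists of the characters for which $\phi$ takes no value in $[-2,2]$ and $\Omega_\phi(2)$ is finite. We use the following known results.

\begin{Theorem}\label{thm:known}\
\begin{enumerate}[(i)]
\item \cite[Theorem 3.1]{TWZ} For every character, any two regions in $\Omega_\phi(2)$ are joined by a chain of neighboring regions in $\Omega_\phi(2)$.
\item \cite{TWZ} The set $\B$ is open. For a character in $\B$ and any $C>0$, only finitely many regions have $|\phi|\le C$.
\item \cite{LX,Ser} A character lies in $\B$ if and only if it is primitive-stable. This means that an orbit map from the Cayley tree to $\HH$ sends the axes of all primitive elements to uniform quasi-geodesics.
\end{enumerate}
\end{Theorem}

A \emph{wall} is the set of characters at which a given region has value in $(-2,2)$. Walls are disjoint from $\B$.

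\subsection{Neighbors around a region}
Define polynomials
\begin{align*}
\sS_j(x)&=(-1)^{j-1}U_{2j}(x)=\sum_{i\ge0}(-1)^i\binom{j+i}{2i+1}x^{2i+1},\\
\sC_j(x)&=(-1)^{j}U_{2j+1}(x)=\sum_{i\ge0}(-1)^i\binom{j+i}{2i}x^{2i},
\end{align*}
for $j\in\Z$, and put
\begin{equation}\label{eq:uz}
u_j=z\,\sS_j(x)+y\,\sC_j(x),\qquad z_j=z\,\sC_{j-1}(x)-y\,\sS_j(x).
\end{equation}
Apply \eqref{eq:neigh} to $X$, with $w_0=y$ and $w_1=z$. This gives $w_{-2j}=(-1)^ju_j$ and $w_{1-2j}=(-1)^jz_j$.

Let $Y_j$ be the neighbor of $X$ with value $(-1)^ju_j$, so that $Y_0=Y$. Applying \eqref{eq:neigh} again, the neighbors of $Y_j$ have values, up to sign,
\begin{equation}\label{eq:w}
w_{j,n}=U_n(u_j)\,z_j-U_{n-1}(u_j)\,x\qquad(n\in\Z).
\end{equation}
Here $n=0$ corresponds to $X$.

Exchanging $x$ and $y$ gives functions $u_j^*$ and $w^*_{j,n}$. Up to sign, these are the values of neighbors $X_j$ of $Y$ and of the neighbors of $X_j$.

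\begin{Lemma}\label{lem:growth}
In \eqref{eq:neigh}, suppose that $|u|\le2$, $|w_0|\le1$ and $|w_1|\ge6$. Then for all $n\in\Z$,
$$|w_n|\ge \tfrac16\,|n|\,|\Im u|\,|w_1|-1 .$$
\end{Lemma}

\begin{proof}
The identity $U_n^2-uU_nU_{n-1}+U_{n-1}^2=1$ gives $|U_{n-1}|\le1+3|U_n|$. Therefore
$$|w_n|\ge|U_n|(|w_1|-3)-1\ge\tfrac12|U_n||w_1|-1.$$
We may assume $\Im u\neq0$. Write $u=2\cos\vartheta$ and $b=|\Im\vartheta|$. Then $|\Im u|\le2\sinh b$ and $|\sin\vartheta|^2=|1-u^2/4|\le2$. Also $|\sin n\vartheta|\ge\sinh(|n|b)\ge|n|\sinh b$. Hence $|U_n|\ge|n||\Im u|/3$.
\end{proof}

\section{Estimates on Markoff maps}\label{s:markoff}

Throughout, $(k,l)$ is a pair of positive integers with
\begin{equation}\label{eq:pell}
l^2-2k^2=-1,
\end{equation}
and $k$ is large. There are infinitely many such pairs, $k=1,5,29,169,\dots$, and distinct values of $k$ differ by a factor of at least $5$. For $z\ne0$ we put
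$$t=1/z,\qquad P=kxz,\qquad Q=kyz,$$
so that $x=tP/k$ and $y=tQ/k$. In this section all implied constants are absolute.

\subsection{Oblique coordinates}
Our estimates have to remain valid as $t$ approaches the real axis. For this reason we use $1,t$ rather than $1,i$ as a real basis of $\C$. Suppose that $\Im t>0$ and $|t|\le1/3$, and write
$$w=f(w)+h(w)\,t,\qquad f(w),h(w)\in\R,\qquad \|w\|=|f(w)|+|h(w)|.$$
Then $w$ is real if and only if $h(w)=0$. Likewise $w/t$ is real if and only if $f(w)=0$, and in that case $w/t=h(w)$. In general,
\begin{equation}\label{eq:signs}
\Im w=h(w)\Im t,\qquad \Im(w/t)=-f(w)\,\Im t/|t|^2 .
\end{equation}
From $t^2=-|t|^2+2(\Re t)t$ we obtain
\begin{equation}\label{eq:prod}
\begin{aligned}
f(vw)&=f(v)f(w)-|t|^2h(v)h(w),\\
h(vw)&=f(v)h(w)+h(v)f(w)+2(\Re t)h(v)h(w).
\end{aligned}
\end{equation}
It follows that $\|vw\|\le\|v\|\|w\|$. We also have $\|t\|=1$, $\|t^2\|\le3|t|$, and
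\begin{equation}\label{eq:t2}
\bigl|f(t^2w)+|t|^2f(w)\bigr|\le2|t|^3\|w\|,\qquad
\bigl|h(t^2w)-2(\Re t)f(w)\bigr|\le5|t|^2\|w\|.
\end{equation}
In this section, $O(\varepsilon)$ denotes a number $w$ with $\|w\|\le C\varepsilon$. For real numbers this is the usual meaning.

\subsection{The box}
Let $\K_k\subset\X$ be the set defined by $\Im t>0$ and
\begin{equation}\label{eq:box}
|t|\le\frac2k,\qquad |f(P)-1|,\ |f(Q)-1|\le\frac1{10},\qquad |h(P)|,\ |h(Q)|\le\frac3k .
\end{equation}
It is symmetric in $x$ and $y$.

\begin{Lemma}\label{lem:expansion}
On $\K_k$, for $|j|\le2k$ and $m=j/k$, we have $tz_j=1+t^2O(1)$ and
\begin{align}
f(u_j)&=m\,f(P)+|t|^2\Bigl(\frac{m^3}{6}f(P)^3+O(k^{-1})\Bigr),\label{eq:fu}\\
h(u_j)&=m\,h(P)+\frac{f(Q)}k-\frac{m^3}{3}(\Re t)f(P)^3+O(k^{-2}).\label{eq:hu}
\end{align}
In particular $h(u_j)=O(k^{-1})$.
\end{Lemma}

\begin{proof}
For $|j|\le2k+1$, the coefficient of $x^n$ in $\sS_j$ or $\sC_j$ has modulus at most $(5k)^n/n!$. Substitute $x=tP/k$, and use that the norm is submultiplicative and $\|P\|\le2$. We get
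$$\sC_j(x)=1+t^2O(1),\qquad z\,\sS_j(x)=mP-\frac{j^3-j}{6k^3}\,t^2P^3+t^4O(1).$$
Both $y$ and $t^2$ are $O(k^{-1})$. So \eqref{eq:uz} gives the claim about $tz_j$, together with
$$u_j=mP+\frac{tQ}{k}-\frac{m^3}{6}\,t^2P^3+t^2O(k^{-1}).$$
By \eqref{eq:prod},
$$f(tQ)=-|t|^2h(Q),\qquad h(tQ)=f(Q)+O(k^{-2}),\qquad f(P^3)=f(P)^3+O(|t|^2).$$
Formulae \eqref{eq:fu} and \eqref{eq:hu} now follow from \eqref{eq:t2}.
\end{proof}

The next lemma locates the walls of two neighbors of $Y_k$ and $Y_l$.

\begin{Lemma}\label{lem:whisker}
Let $(j,n,a)$ be $(k,3,1)$ or $(l,4,\sqrt2)$. On $\K_k$, the number $-\Im w_{j,n}$ is a positive multiple of a quantity of the form
$$f(u_j)-a+O(|t|^2/k).$$
If $w_{j,n}$ is real, then $|w_{j,n}|=O(k^{-1})$.
\end{Lemma}

\begin{proof}
Write $U_n(u)=(u-a)V(u)$. Then $V(u)=u+1$ in the first case and $V(u)=u(u+\sqrt2)$ in the second. Put $E=V(u_j)\,tz_j$.

By Lemma \ref{lem:expansion} we have $\|E\|=O(1)$, and $f(u_j)/a\in[0.8,1.2]$ for large $k$. By \eqref{eq:prod}, $f(E)=V(f(u_j))+O(|t|^2)\ge1$. Since $tx=t^2P/k$, formula \eqref{eq:w} reads
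$$t\,w_{j,n}=(u_j-a)E+t^2O(k^{-1}).$$
As $h(u_j)=O(k^{-1})$, \eqref{eq:prod} and \eqref{eq:t2} give
\begin{align*}
f(t\,w_{j,n})&=f(E)\bigl(f(u_j)-a+O(|t|^2/k)\bigr),\\
h(t\,w_{j,n})&=\bigl(f(u_j)-a\bigr)h(E)+O(k^{-1}).
\end{align*}
The first claim follows from \eqref{eq:signs}.

If $w_{j,n}$ is real, then $f(tw_{j,n})=0$, so $f(u_j)-a=O(|t|^2/k)$. Hence $w_{j,n}=h(tw_{j,n})=O(k^{-1})$.
\end{proof}

\subsection{The enclosure}

\begin{Definition}\label{def:W}
Let $\W_k$ be the set of points of $\K_k$ which satisfy the eight inequalities
\begin{equation}\label{eq:eight}
\begin{aligned}
\Im u_k&>0,&\Im u_{-k}&>0,&\Im w_{k,3}&<0,&\Im w_{l,4}&>0,\\
\Im u^*_k&>0,&\Im u^*_{-k}&>0,&\Im w^*_{k,3}&<0,&\Im w^*_{l,4}&>0.
\end{aligned}
\end{equation}
\end{Definition}

\begin{Proposition}\label{prop:cage}
Let $k$ be large. Suppose that a point of $\K_k$ satisfies \eqref{eq:eight} with weak inequalities. Then:
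\begin{enumerate}[(i)]
\item all the inequalities in \eqref{eq:box} are strict;
\item if one of the eight functions in \eqref{eq:eight} is real, its value lies in $(-2,2)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By symmetry it is enough to consider $t$, $P$ and the first row of \eqref{eq:eight}.

Since $h(u_k)\ge0$ and $h(u_{-k})\ge0$, formula \eqref{eq:hu} with $m=\pm1$ gives
$$|h(P)|\le\frac{1.1}{k}+\frac13\cdot\frac2k\cdot(1.1)^3+O(k^{-2})<\frac3k .$$

Now let $m=l/k$. By \eqref{eq:pell},
$$m^2=2-k^{-2},\qquad \sqrt2/m=1+\frac1{4k^2}+O(k^{-4}).$$
By Lemma \ref{lem:whisker} and \eqref{eq:fu}, the conditions on $w_{k,3}$ and $w_{l,4}$ become
\begin{align*}
f(P)+|t|^2\Bigl(\frac16f(P)^3+O(k^{-1})\Bigr)&\ge1,\\
f(P)+|t|^2\Bigl(\frac{m^2}6f(P)^3+O(k^{-1})\Bigr)&\le1+\frac1{4k^2}+O(k^{-4}).
\end{align*}
As $|t|\le2/k$, these imply $f(P)=1+O(k^{-2})$. Subtracting the first from the second, we find
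$$|t|^2\Bigl(\frac16+O(k^{-1})\Bigr)\le\frac1{4k^2}+O(k^{-4}).$$
Thus $|t|^2\le(\frac32+O(k^{-1}))k^{-2}$, and so $|t|<2/k$. This proves (i).

If $u_{\pm k}$ is real, it equals $f(u_{\pm k})=\pm1+O(k^{-2})$. If $w_{k,3}$ or $w_{l,4}$ is real, it is $O(k^{-1})$ by Lemma \ref{lem:whisker}. This proves (ii).
\end{proof}

\begin{Corollary}\label{cor:cage}
For large $k$, the set $\W_k$ is open and its boundary in $\X$ is contained in a finite union of walls. Hence $\W_k\cap\B$ is a union of components of $\B$. Different values of $k$ give disjoint sets $\W_k$.
\end{Corollary}

\begin{proof}
Openness follows from Proposition \ref{prop:cage}(i).

Consider a boundary point. There $t=1/z$ is non-zero and $\Im t\ge0$. If $\Im t>0$, the point lies in $\K_k$ and satisfies \eqref{eq:eight} weakly, with at least one equality. It therefore lies on a wall, by Proposition \ref{prop:cage}(ii).

Suppose that $t$ is real. Since $h(P)$ is bounded on $\K_k$, we see from \eqref{eq:signs} that $P$ is real. Then $x=tP/k$ lies in $(-2,2)$, and the point is again on a wall.

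Finally, $k|xz|=|P|\in[0.8,1.2]$ on $\K_k$, so $|xz|$ determines $k$.
\end{proof}

\section{Components of the domain of discontinuity}\label{s:domain}

\subsection{Construction of Bowditch characters}
Fix a large $k$. By \eqref{eq:pell} we have $1/k<\sqrt2/l$, so we may choose a transcendental number
$$\xi=\xi_k\in\bigl(1/k,\ \sqrt2/l\bigr).$$
Consider the characters
$$\chi_k(t)=(\xi t,\ \xi t,\ 1/t).$$
From now on $O(\cdot)$ refers to the usual modulus, and constants may depend on $k$.

\begin{Proposition}\label{prop:exist}
Let $\varepsilon>0$. If $t\neq0$ is sufficiently small and $\Im t\ge\varepsilon|t|$, then $\chi_k(t)\in\W_k\cap\B$. Moreover, $X$ and $Y$ are the only regions on which $|\phi|\le\xi/2$.
\end{Proposition}

\begin{proof}
Here $P=Q=k\xi$ is real and equals $1$ up to an error of at most $k^{-2}$. So $\chi_k(t)\in\K_k$. For each fixed $j$ and $n$, as $t\to0$,
\begin{equation}\label{eq:asymp}
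u_j=j\xi+\xi t+O(|t|^2),\qquad tz_j=1+O(|t|^2),\qquad t\,w_{j,n}=U_n(j\xi)+O(|t|).
\end{equation}
In particular $\Im u_j\ge\varepsilon\xi|t|/2$ for small $t$. Since $k\xi>1$ and $0<l\xi<\sqrt2$, we have $U_3(k\xi)>0$ and $U_4(l\xi)<0$. As $\Im(1/t)\le-\varepsilon/|t|$, the first row of \eqref{eq:eight} holds for small $t$. The second row is the same, because $x=y$. Thus $\chi_k(t)\in\W_k$.

We now determine $\Omega_\phi(2)$. Let $M=18/(\varepsilon\xi)$.

\emph{Neighbors of $X$.} We have $|\Im x|\,|z|\ge\varepsilon\xi$. By Lemma \ref{lem:growth}, the neighbors of $X$ with index $|n|>M$ have $|\phi|>2$. The finitely many neighbors with odd index $|n|\le M$ have values $\pm z_j$, which tend to infinity as $t\to0$. So, for small $t$, the neighbors of $X$ in $\Omega_\phi(2)$ are among the $Y_j$ with $|j|\le M$.

\emph{Neighbors of $Y_j$.} Suppose that $0<|j|\le M$ and $|u_j|\le2$. By \eqref{eq:asymp}, $|\Im u_j||z_j|\ge\varepsilon\xi/4$ for small $t$. So Lemma \ref{lem:growth} gives $|w_{j,n}|>2$ for $|n|>4M$. For $0<|n|\le4M$ we have $U_n(j\xi)\neq0$, because $\xi$ is transcendental, and hence $w_{j,n}\to\infty$ as $t\to0$. Thus, for small $t$, the only neighbor of $Y_j$ in $\Omega_\phi(2)$ is $X$.

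The same statements hold with $X$ and $Y$ exchanged. By Theorem \ref{thm:known}(i),
$$\Omega_\phi(2)\subset\{X,Y\}\cup\{X_j,Y_j : 0<|j|\le M\}.$$
This set is finite, and $\phi$ is non-real on it. Hence $\chi_k(t)\in\B$. The last assertion follows from \eqref{eq:asymp}.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\begin{Lemma}\label{lem:dense}
For large $k$, every character in $\W_k\cap\B$ has dense image in $\PSL$.
\end{Lemma}

\begin{proof}
We write $A,B$ also for their images in $\SL$. On $\K_k$ we have $|x|,|y|\le2|t|/k$ and $0<|\mu-4|\le2|t|^{-2}$. The standard trace identities give
$$(\tr A^2)^2-4=x^2(x^2-4),\qquad \tr[A^2,B^2]-2=x^2y^2(\mu-4).$$
The elements $A^2$ and $B^2$ are loxodromic. They have no common fixed point, because the second quantity is non-zero. So they generate a non-elementary group.

For large $k$, the moduli of the two quantities add up to less than $1$. By J{\o}rgensen's inequality \cite{Jor}, this group is not discrete.

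A non-elementary, non-discrete subgroup of $\PSL$ either is dense or preserves a circle. In the second case all squared traces are real. But $u_k$ is close to $1$ and is not real, so $u_k^2$ is not real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Corollary \ref{cor:cage} and Proposition \ref{prop:exist}, each $\W_k$ with $k$ large contains a component $\mathcal V_k$ of $\B$. Lemma \ref{lem:dense} gives (i).

Fix $\chi\in\B$, and let $H$ be the set of $\theta\in\Out(F_2)$ for which $\theta\chi$ lies in $\W_k$ for some large $k$. If $\theta\in H$, then $\theta^{-1}X$ and $\theta^{-1}Y$ belong to the finite set $\Omega_\phi(2)$ of $\chi$. An outer automorphism is determined up to finite ambiguity by its effect on two neighboring regions. So $H$ is finite.

Taking $\chi\in\mathcal V_k$, we conclude that the stabiliser of $\mathcal V_k$ is finite. Since the sets $\W_k$ are disjoint, we also conclude that the orbit of $\mathcal V_k$ contains only finitely many $\mathcal V_{k'}$. A subsequence of the $\mathcal V_k$ therefore lies in distinct orbits.
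\end{proof}

The $\PSL$ character variety of $F_2$ is the quotient of $\X$ by a finite group of sign changes. So the theorem holds there too.

\section{Relative character varieties}\label{s:relative}

\subsection{The one-holed torus}

\begin{proof}[Proof of Theorem \ref{thmB}(i)]
Choose $N$ large values $k_1<\dots<k_N$ of $k$. Let $\tau$ be the square root of $1/\mu$ in the upper half-plane. Then $\Im\tau\ge2\varepsilon|\tau|$, where $\varepsilon\in(0,1/20)$ depends only on $\delta$. Let $D$ be the closed disc of radius $\varepsilon|\tau|/2$ about $\tau$. It lies in the region $\Im t\ge\varepsilon|t|$.

On $\K_{k_i}$ we have $\mu=t^{-2}+O(1)$. So, for $|\mu|$ large, $t$ lies in the interior of $D$ at every point of $\K_{k_i}\cap\X_\mu$. In particular $\W_{k_i}\cap\X_\mu$ is bounded.

Let $\xi=\xi_{k_i}$. The character $\chi_{k_i}(t)$ lies in $\X_\mu$ when
$$\mu t^2=1-\xi^2t^3+2\xi^2t^4 .$$
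By the implicit function theorem, for $|\mu|$ large this equation has a solution $t\in D$. By Proposition \ref{prop:exist}, we obtain a point $\chi_i\in\W_{k_i}\cap\B\cap\X_\mu$. By Corollary \ref{cor:cage}, its component in $\B\cap\X_\mu$ is contained in $\W_{k_i}$, and so it is bounded.

On $\K_{k_j}\cap\X_\mu$ we have
\begin{equation}\label{eq:size}
\frac34\cdot\frac{|\tau|}{k_j}\le|x|,|y|\le\frac54\cdot\frac{|\tau|}{k_j}.
\end{equation}
Suppose that a mapping class takes $\chi_i$ into $\W_{k_j}$. Then $\chi_i$ has a region whose value has modulus in the range \eqref{eq:size}. For $|\mu|$ large this modulus is less than $\xi_{k_i}/2$, so the region is $X$ or $Y$, by Proposition \ref{prop:exist}. The ranges \eqref{eq:size} for different $j$ are disjoint, so $i=j$. Hence the $N$ components lie in distinct orbits.
\end{proof}

\subsection{The four-holed sphere}
We recall the setting of \cite{MPT}. The variety $\X_{(a,b,c,d)}$ is the surface
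\begin{equation}\label{eq:cubic}
x^2+y^2+z^2+xyz=px+qy+rz+s,
\end{equation}
where
$$p=ab+cd,\quad q=bc+ad,\quad r=ac+bd,\quad s=4-a^2-b^2-c^2-d^2-abcd.$$
Simple closed curves again correspond to the regions of the tree. The value of each region is a polynomial in $x,y,z,p,q,r$.

At $(a_0,0,0,0)$ we have $(p,q,r,s)=(0,0,0,\mu)$. Changing the signs of all values then identifies the surface, its Markoff maps and its Bowditch set with those of $\X_\mu$. The two mapping class groups act on the tree as commensurable groups.

We need one further result. By the Fibonacci growth theorem of \cite{MPT} and the main theorem of \cite{Sch}, the Bowditch characters of the four-holed sphere are exactly the simple-stable ones. Consequently they form an open set in the full character variety, where the boundary traces vary. On this set, the lengths of simple closed curves are bounded below by a locally uniform multiple of their word lengths.

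\begin{proof}[Proof of Theorem \ref{thmB}(ii)]
We make the sign change above, and keep $\mu$, $D$ and $k=k_i$ as in part (i). Let $\K$ be the compact set of points $(x,y,z)\in\K_k$ with $t\in D$.

Each of the eight functions in \eqref{eq:eight} is, up to sign, the value of a region. It therefore has a perturbation depending on $(p,q,r)$, which converges to it uniformly on $\K$ as $(p,q,r)\to0$. By compactness, both conclusions of Proposition \ref{prop:cage} remain true on $\K$ for the perturbed functions.

Let $(a,b,c,d)$ be close to $(a_0,0,0,0)$. Then $t$ lies in the interior of $D$ at all points of $\K$ on the surface \eqref{eq:cubic}. So the perturbed inequalities define a bounded open subset $\W'_k$ of the surface, whose boundary is contained in walls.

The unperturbed surface is smooth at $\chi_i$. Thus the perturbed surface contains a point $\chi_i'$ near $\chi_i$. This point lies in $\W'_{k_i}$, and it is a Bowditch character by the openness recalled above. Its component is contained in $\W'_{k_i}$, so it is bounded.

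By the locally uniform growth of lengths, $X$ and $Y$ are still the only regions of $\chi_i'$ with $|\phi|\le\xi_{k_i}/2$. The estimate \eqref{eq:size} holds on $\W'_{k_j}$. As before, the components lie in distinct orbits.
\end{proof}

\subsection{Fatou components}
A point is in the Fatou set if it has a neighborhood on which every sequence of mapping classes has a subsequence that converges, or tends to infinity, locally uniformly. The Bowditch set is contained in the Fatou set, and walls are disjoint from it \cite{RR}.

We recall the reason for the second fact. At a point where a curve has trace in $(-2,2)$, the orbit under the Dehn twist about that curve is bounded. It tends to infinity at all points where the trace is outside $[-2,2]$ and outside a finite exceptional set \cite[\S3]{MPT}, and such points are dense.

The Fatou component of $\chi_i$, or of $\chi'_i$, therefore cannot leave the bounded set $\W_{k_i}\cap\X_\mu$, or $\W'_{k_i}$. This completes the proof of Theorem \ref{thmB}.

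\section{Surfaces of higher complexity}\label{s:higher}

Let $\Sigma$ be as in Theorem \ref{thmC}, and fix a Cayley tree for the free group $\pi_1(\Sigma)$. A representation is \emph{simple-stable} if an orbit map to $\HH$ sends the axes of all essential non-peripheral simple closed curves to uniform quasi-geodesics. By Minsky's argument \cite{Min}, such characters form an open set on which the mapping class group acts properly discontinuously. For $\Sigma=T$ this set is $\B$, so we assume $\Sigma\ne T$.

We may then write $\Sigma$ as the union of $T$ and a surface $\Sigma'$, not a disc, glued along a boundary arc. Taking the base point on this arc, we have $\pi_1(\Sigma)=F_2*\pi_1(\Sigma')$.

The point is to extend our representations from $T$ to $\Sigma$. Let $K\in F_2$ be the boundary loop of $T$. Let $\A\subset F_2$ be the set of non-trivial elements represented by simple loops at the base point. In this section $\|\cdot\|$ is the operator norm, and $o\in\HH$ is the point for which $d(o,go)=2\log\|g\|$.

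\begin{Lemma}\label{lem:based}
Let $\rho$ have character in $\B$, and suppose that $\rho(K)$ is loxodromic. Then:
\begin{enumerate}[(i)]
\item the reduced words of the elements of $\A$ map to uniform quasi-geodesic segments;
\item the closure of the set of fixed points of the elements of $\rho(\A)$ has measure zero in $\partial\HH$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Give $T$ a hyperbolic metric with geodesic boundary. Each side of each interior simple closed geodesic is joined to the base point by an arc of bounded length in its complement. Indeed, the shortest arc to $\partial T$ gives one side, and its image under the elliptic involution gives the other. Going along such an arc, around the geodesic and back, we obtain a subset $\A_0\subset\A$.

An arc joining two boundary components of a pair of pants is unique up to boundary twists. Therefore
$$\A=\{K^{\pm1}\}\cup\{K^nGK^{-n}: G\in\A_0,\ n\in\Z\}.$$

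Each $G\in\A_0$ is conjugate to a cyclically reduced primitive word by an element of bounded length. By Theorem \ref{thm:known}(iii), its reduced word maps to a uniform quasi-geodesic. Moreover $\|\rho(G)\|\asymp|u|$, where $u=\tr\rho(G)$ and the constants are independent of $G$.

Normalize so that $\rho(K)=\operatorname{diag}(\lambda,\lambda^{-1})$ with $|\lambda|>1$, and let $g_{ij}$ be the entries of $\rho(G)$. For one choice of sign, $K^{\pm1}G$ is conjugate to $G$. Equating traces gives $g_{22}=\lambda^{\pm1}g_{11}$. Since $\mu=\lambda+\lambda^{-1}+2$, we obtain
$$g_{12}g_{21}=u^2/\mu-1 .$$

We claim that $u^2\ne\mu$. Otherwise the neighbors of this region would satisfy $w_0^2+w_1^2-uw_0w_1=0$. They would then form a geometric progression tending to zero at one end, or vanish identically, contrary to the BQ-conditions.

By Theorem \ref{thm:known}(ii), it follows that $|g_{12}g_{21}|\asymp|u|^2$. As all entries are $O(|u|)$, we conclude that
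\begin{equation}\label{eq:entries}
|g_{12}|\asymp|g_{21}|\asymp|u|\asymp\|\rho(G)\| .
\end{equation}
Hence $\|\rho(K^nGK^{-n})\|\asymp|\lambda|^{2|n|}\|\rho(G)\|$. So the distances travelled by the three quasi-geodesics for $K^n$, $G$ and $K^{-n}$ add up, with bounded error. Their concatenation is thus a uniform quasi-geodesic, which proves (i).

Let $F$ be the closure of the set of fixed points of $\rho(\A_0)$. By \eqref{eq:entries}, $F$ is a compact subset of $\C^*$. By the theorem of Birman and Series \cite{BS}, only polynomially many words of length $n$ occur along axes of simple closed curves. By primitive stability, the first $n$ letters of such a ray determine its endpoint up to an exponentially small error. So $F$ has measure zero.

The closure in (ii) is $\{0,\infty\}\cup\bigcup_n\lambda^{2n}F$, which also has measure zero.
\end{proof}

\begin{Proposition}\label{prop:extend}
Every $\rho$ as in Lemma \ref{lem:based} extends to a simple-stable representation of $\pi_1(\Sigma)$.
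\end{Proposition}

\begin{proof}
Choose $\zeta\in\partial\HH$ outside the closure in Lemma \ref{lem:based}(ii), and a unit vector $v\in\C^2$ representing it.

Let $g\in\rho(\A)$. The zeros of the quadratic form $w\mapsto\det(gw,w)$ are the fixed points of $g$. The size of this form is comparable to the norm of the traceless part of $g$. This in turn is comparable to $\|g\|$, since the translation lengths in $\rho(\A)$ are bounded below. Hence $|\det(gv,v)|\ge c\|g\|$ for some $c>0$ independent of $g$.

Let $o_L$ be the point at distance $L$ from $o$ towards $\zeta$. The horosphere at $\zeta$ through $o_L$ and its image under $g$ are at signed distance $2L+2\log|\det(gv,v)|$. Therefore
\begin{equation}\label{eq:junction}
d(o_L,g\,o_L)\ge2L+d(o,go)-C
\end{equation}
for all $L\geq 0$, with $C$ independent of $g$ and $L$.

Take a Schottky representation $\rho'$ of $\pi_1(\Sigma')$, a base point $o'\in\HH$, and a point $\zeta'$ outside the limit set. The same argument gives the analogue of \eqref{eq:junction} for all non-trivial elements of the image. Conjugate $\rho'$, together with $o'$ and $\zeta'$, so that $o'=o_L$ and the ray from $o'$ to $\zeta'$ passes through $o$. We claim that $\rho*\rho'$ is simple-stable for large $L$.

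Curves contained in $T$ or in $\Sigma'$ give uniform quasi-geodesics. Put any other simple closed curve in minimal position with respect to the gluing arc. It then reads as a cyclic word $g_1h_1\cdots g_mh_m$ with $g_i\in\A$ and $1\ne h_i\in\pi_1(\Sigma')$.

Its axis maps to within bounded distance of a path made of uniform quasi-geodesic pieces, one for each $g_i$ and $h_i$, separated by translates of the segment $[o,o']$. By \eqref{eq:junction} and its analogue, each piece together with its two adjacent segments lies within a distance of a geodesic that is bounded independently of $L$. Consecutive such unions overlap in a segment of length $L$. For $L$ large, the local-to-global principle shows that the whole path is a quasi-geodesic, with constants independent of the curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Restriction to $T$ maps the simple-stable characters of $\Sigma$ continuously to $\B$. On $\W_k$ the boundary trace $\mu-2$ is large, so $K$ is loxodromic. By Propositions \ref{prop:exist} and \ref{prop:extend}, for each large $k$ some simple-stable character restricts to a point of $\W_k$. By Corollary \ref{cor:cage}, its whole component $\mathcal C_k$ restricts into $\W_k\cap\B$. By Lemma \ref{lem:dense}, every character in $\mathcal C_k$ has dense image.

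Fix a simple-stable character $\chi$, and suppose that $\theta\chi\in\mathcal C_k$ for some mapping class $\theta$. Then $\theta^{-1}X$ and $\theta^{-1}Y$ are simple closed curves, meeting once, whose traces under $\chi$ have modulus less than $2$. There are only finitely many such pairs. Each pair leaves at most two possibilities for $|xz|$, and hence for $k$. So each orbit of components contains only finitely many of the $\mathcal C_k$.
\end{proof}

\section{Concluding remarks}\label{s:conclusion}

Our construction needs a large boundary trace on the one-holed torus. It therefore says nothing about Bowditch's original conjecture for type-preserving representations. Nor does it decide whether the simple-stable $\PSL$ characters of a closed surface are all quasi-Fuchsian. Theorems \ref{thmA} and \ref{thmB} do show that the BQ-conditions alone, without some control of the peripheral holonomy, do not force a character to lie in the component of a discrete one.

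Each set $\W_k$ reaches infinity in the direction of large $\mu$, and a given surface $\X_\mu$ meets only finitely many of these sets. We do not know whether $\B$ has a bounded component in $\C^3$. We also do not know whether a single relative character variety can contain infinitely many orbits of components.

For the four-holed sphere we have treated only the relative varieties, since our walls do not confine the parameters $p,q,r$. For the same reason Theorem \ref{thmC} omits planar surfaces.

Finally, a primitive-stable representation of $F_n$ is Schottky on every proper free factor \cite{Min}. So for $n\ge3$ our examples do not extend to primitive-stable representations, and they do not settle whether that set is connected.

\end{document}
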